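# The link-homotopy classification of surfaces in the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Audoux, Bellingeri, Meilhan and Wagner classified ribbon tubes and ribbon torus-links up to link homotopy. We classify all link maps of closed oriented surfaces in $S^4$, of any genus and with any number of components. The complete invariant is the reduced peripheral system together with an element of $\pi_4$ of an explicit 2-connected complex, and we determine its range. We also extend the classification of tubes to all embedded codimension two tubes of dimension at least two, and prove that link homotopy of embedded surface-links is undecidable.

## 1. Results

A *link map* is a continuous map under which distinct components have disjoint images. A *link homotopy* is a homotopy through link maps. Throughout, $n\ge2$, and $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_n$ is a union of closed connected oriented surfaces.

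### Previous work

The main theorem of [ABMW] identifies ribbon tubes in $B^4$, up to link homotopy, with the group $\mathrm{Aut}_C(RF_n)$ of basis-conjugating automorphisms of the reduced free group. That paper deduces a classification of ribbon torus-links, and asks what happens without the ribbon hypothesis. The best related results known to me are these.

- Audoux, Meilhan and Wagner [AMW] classified all embedded tubes in $B^4$, and *ribbon* tubes in higher dimensions. They showed that their method does not reach general torus-links, and posed that classification as a problem.
- Embedded spherical links in $S^4$ are link-homotopically trivial (Bartels–Teichner [BT]). The same holds in codimension two in higher dimensions (Bartels [Ba], Borodzik–Powell–Teichner [BPT]).
- Link maps of *two spheres* in $S^4$ are classified by Kirk's invariants (Schneiderman–Teichner [ST]).
- Audoux, Meilhan and Yasuhara [AMY1] defined Milnor invariants of surface-links, and classified embedded punctured spheres and 3-component spun links. Further invariants appear in [AMY2, St, Mar].

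I know of no earlier classification of general torus-links, or of link maps of three or more spheres in $S^4$.

### New results

A group $G$ with generators $x_1,\dots,x_n$ is *reduced* if the normal closure $A_i$ of each $x_i$ is abelian. Such a group is nilpotent, and $RF_n$ is the universal one. Put $Q_i=G/A_i$.

Let $F=\bigsqcup F_i$ be a union of based connected manifolds. A *peripheral system* $P=(G,x_i,\lambda_i)$ on $F$ consists of a reduced group and homomorphisms $\lambda_i:\pi_1F_i\to Q_i$, with images $H_i$, such that

$$G=RF_n/\langle\!\langle\,[x_i,w]\ :\ 1\le i\le n,\ w\in RF_n\text{ maps into }H_i\,\rangle\!\rangle .$$

An *isomorphism* $P\to P'$ consists of an isomorphism $\alpha:G\to G'$ and elements $q_i\in Q_i'$ with $\alpha(x_i)=q_ix_i'q_i^{-1}$ and $\alpha\lambda_i=q_i\lambda_i'q_i^{-1}$.

In §3 we associate to a system $P$ on $\Sigma$, algebraically and functorially, a 2-connected complex $Z_P$ and a homomorphism $\deg:\pi_4(Z_P)\to\mathbb Z^n$. A link map $f$ has a system $P(f)$ and an invariant $\theta(f)\in\pi_4(Z_{P(f)})$.

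**Theorem A.** *The assignment $f\mapsto(P(f),\theta(f))$ is a bijection from link-homotopy classes of link maps $\Sigma\to S^4$ to isomorphism classes of pairs $(P,\theta)$, where $P$ is a peripheral system on $\Sigma$ and $\theta\in\pi_4(Z_P)$ has degree $(1,\dots,1)$.*

For unparametrized links, divide both sides by the orientation-preserving diffeomorphisms of the $\Sigma_i$.

Fix disjoint flat $k$-discs $D_1,\dots,D_n$ in the interior of $B^{k+1}$. A *$k$-tube* is a smooth proper embedding of $n$ copies of $S^{k-1}\times I$ in $B^{k+1}\times I$ that agrees on the boundary with $\bigsqcup\partial D_i\times I$.

**Theorem B.** *For every $k\ge2$, the $k$-tubes, ribbon or not, modulo link homotopy rel boundary, form a group isomorphic to $\mathrm{Aut}_C(RF_n)$.*

A short computation with Theorem A extends the main theorem of [ST] to every genus.

**Theorem C.** *Consider link maps $\Sigma_1\sqcup\Sigma_2\to S^4$ for which every loop in either source surface has linking number zero with the other component. They are classified by their two Kirk invariants. In particular, the embedded ones are link-homotopically trivial.*

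Theorem A does not compute $\pi_4(Z_P)$ in general. The last theorem shows that no classification can be algorithmic, in contrast with the case of classical links [HL].

**Theorem D.** *From an integer polynomial one can effectively construct two embedded surface-links $L_0,L_2$ with the same peripheral system, with $L_0$ ribbon, such that:*

1. *if the polynomial has an integer zero, then $L_2$ is link-homotopic to $L_0$;*
2. *otherwise, $L_2$ is not link-homotopic to any ribbon surface-link.*

*Hence, by Matiyasevich's theorem [Mat], it is undecidable whether two embedded surface-links are link-homotopic, and whether a given one is link-homotopic to a ribbon link.*

Besides standard topology, we use two geometric results.

**[BT, Theorem 5].** If $F$ is a closed surface and $F\times I\to S^4\times I$ is a link concordance (a link map for which the preimage of $S^4\times\{j\}$ is $F\times\{j\}$, $j=0,1$), then its ends are link-homotopic.

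**[BPT, §1.1].** For $k\ge2$, every smooth embedding $\bigsqcup S^k\to S^{k+2}$ is link-homotopically trivial. We use this only for Theorem B.

The idea of mapping the ambient sphere to a space built from a nilpotent quotient is due to Orr [Or]. The use of finger moves in Lemma 3 comes from [BT].

## 2. Reduced groups

Let $W$ be $S^m$, $B^m$ or $S^{m-1}\times I$, with $m\ge4$. A *generic map* is a proper PL link map $f:F=\bigsqcup F_i\to W$ in general position, where the $F_i$ are compact connected oriented $(m-2)$-manifolds. Link maps and link concordances can be approximated by generic maps.

A generic map is a locally flat embedding off a codimension two subpolyhedron of $F$. So the meridians of $F_i$ are all conjugate, and filling in $f(F_i)$ kills exactly their normal closure.

Let $G_f$ be the quotient of $\pi_1(W-f(F))$ in which any two meridians of the same component commute. It is a product of abelian normal subgroups, hence nilpotent. A *basing*, meaning a path from the base point to each component, gives meridians $x_i$. These normally generate $G_f$, and therefore generate it. Since $f(F_i)$ misses the other components, we also get maps $\lambda_i:\pi_1F_i\to Q_i$.

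**Lemma 1.** *$P(f)=(G_f,x_i,\lambda_i)$ is a peripheral system.*

*Proof.* This is Milnor's argument [Mi]; for surfaces see also [AMY1]. A generic projection to a hyperplane gives the usual Wirtinger presentation. The singular set of $f$ contributes nothing, since its projection has codimension at least three.

For each component, choose a spanning tree in the adjacency graph of its sheets. The presentation then has generators $x_i,y_s$ and relations
$$y_s=w_sx_{i(s)}w_s^{-1},\qquad [x_i,l_{ir}]=1,$$
where the words $l_{ir}$ represent generators of $H_i$ modulo $A_i$. For given $x_i$, the first family has a unique solution $(y_s)$ in any nilpotent group, by induction along the lower central series. Substituting the solution in $RF_n$ into the second family gives the required presentation. ∎

**Lemma 2.** *Let $P,P'$ be systems, possibly on different manifolds. If $\rho:G\to G'$ sends each $x_i$ to $x_i'$ and each $H_i$ onto $H_i'$, then $\rho$ is an isomorphism.*

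*Proof.* The map is onto. Its kernel $K$ is normally generated by elements $[x_i,wak]$, where $w$ maps into $H_i$, $a\in A_i$ and $k\in K$. Both $w$ and $a$ commute with $x_i$. Thus $K=[G,K]$, and nilpotence gives $K=1$. ∎

In particular, the reduced group of each end of a generic link concordance maps isomorphically to that of the concordance.

**Lemma 3.** *After finitely many finger moves, each of a component through itself, $\pi_1(W-f(F))=G_f$. The complement of the components other than the $i$-th then has fundamental group $Q_i$.*

*Proof.* A finger move along an arc adds exactly the relation that the two meridians joined by the arc commute (van Kampen; see [BT, §3]). Since $G_f$ is finitely presented, finitely many such relations suffice. ∎

## 3. The invariant

### 3.1. The complex

Let $P$ be a system on $\Sigma$. Give $\Sigma_i$ its usual cell structure with one vertex. Let $\widetilde\Sigma_i$ be the principal $Q_i$-cover determined by $\lambda_i$, with base vertex $e_i$. Write $C=(C_2\to C_1\to C_0)$ for its cellular chain complex, so that $H_0(C)=\mathbb Z[Q_i/H_i]$. Define
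$$\mu:C_0\to A_i,\qquad \mu(qe_i)=qx_iq^{-1}.$$
Then $\mu\partial=0$, because $H_i$ fixes $x_i$.

Define a simplicial set $Z_i$ as follows. A $p$-simplex consists of elements $g_{ab}\in G$ and $\tau_{a_0\dots a_k}\in C_{k-2}$, $k\ge2$, indexed by increasing sequences in $\{0,\dots,p\}$, such that
$$g_{ab}g_{bc}=\mu(\tau_{abc})\,g_{ac},\tag{1}$$
$$\partial\tau_{a_0\dots a_k}=g_{a_0a_1}\tau_{a_1\dots a_k}+\sum_{j=1}^k(-1)^j\tau_{a_0\dots\widehat{a_j}\dots a_k}\qquad(k\ge3).\tag{2}$$
Faces are restrictions. Degeneracies use $g=1$ and $\tau=0$ on sequences with a repetition. This is the nerve of a crossed complex, as in [BH].

The simplices with $\tau=0$ form the nerve $BG$. Set
$$Z=Z_P=Z_1\cup_{BG}\dots\cup_{BG}Z_n .$$
An isomorphism of systems induces an isomorphism of these complexes, through $e_i\mapsto q_ie_i'$.

Reducing $g$ modulo $A_i$ gives a map $Z_i\to BQ_i$. It is a product over each simplex. Its fibre is, by definition, the Dold–Kan simplicial abelian group of the complex
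$$C_2\to C_1\to C_0\to A_i,\qquad\text{in degrees }4,3,2,1.\tag{3}$$
So it is a Kan fibration. The subfibration $BG\to BQ_i$ corresponds to the subcomplex $A_i$. Hence $(Z_i,BG)$ is 1-connected, $\pi_1Z_i=Q_i$, and $\pi_2(Z_i,BG)=\mathbb Z[Q_i/H_i]$. The generator $e_i$ is a disc bounded by $x_i$.

**Lemma 4.** *$Z$ is 2-connected.*

*Proof.* By van Kampen, $\pi_1Z=G/A_1\cdots A_n=1$. By the relative Hurewicz theorem, $H_2(Z,BG)=\bigoplus\mathbb Ze_i$, which maps isomorphically to $H_1(G)=\mathbb Z^n$. So $H_2(G)\to H_2(Z)$ is onto.

By Hopf's formula, $H_2(G)$ is generated by the tori of commuting pairs $(x_i,w)$, where $w$ maps into $H_i$. Surgery along the disc $e_i$ turns such a torus into the sphere $we_i-e_i$. This is zero in $\pi_2Z_i\subset\mathbb Z[Q_i/H_i]$. ∎

Consequently $\pi_4(Z)$ is stable, and Whitehead's exact sequence reads
$$\pi_3(Z)\otimes\mathbb Z/2\longrightarrow\pi_4(Z)\longrightarrow H_4(Z)\longrightarrow0.\tag{4}$$
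The first map is composition with the suspended Hopf map.

The projection $C_2\to C_2(\Sigma_i)=\mathbb Z$ turns $\tau_{01234}$ into an integral 4-cocycle on $Z_i$ that vanishes on $BG$. Extended by zero to $Z$, it defines the $i$-th coordinate of $\deg$.

### 3.2. Maps to $Z_i$

Let $(N,Y)$ be a finite CW pair with a map $N\to BQ_i$ and a lift $Y\to BG$. Let $o(N,Y)\in H^2(N,Y;A_i)$ be the obstruction to extending this lift. We write $H^2(N,Y;C)$ for hypercohomology, in which a 2-cochain has components in $C^k(N,Y;C_{k-2})$. These coefficients are twisted by $Q_i$.

**Lemma 5.** *Each lift $\Theta:N\to Z_i$ extending the given one on $Y$ has a class $\tau(\Theta)\in H^2(N,Y;C)$ with $\mu\tau(\Theta)=o(N,Y)$. Every class satisfying this equation occurs. If $H^1(N,Y;A_i)=0$, the class determines $\Theta$ up to homotopy rel $Y$.*

*Proof.* Since both maps to $BQ_i$ are Kan fibrations, we may work simplicially. Lift the edge labels of $N$ to $G$, extending those on $Y$. The defect $g_{ab}g_{bc}g_{ac}^{-1}$ is a cocycle representing $o(N,Y)$.

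Equation (2) says that $\tau$ is a cocycle, and (1) says that $\mu\tau$ equals the defect. If these two are merely cohomologous, correct $g$ by an $A_i$-valued 1-cochain.

Two solutions differ by a relative cocycle with coefficients in (3), and are homotopic if it is a coboundary. The long exact sequence for the subcomplex $A_i$ of (3) gives the last assertion. ∎

If $\widetilde N$ is the $Q_i$-cover of $N$, put $E(N)=(\widetilde N\times\widetilde\Sigma_i)/Q_i$. This is a covering space of $N\times\Sigma_i$.

Suppose that $N\subset W$ is a compact codimension zero submanifold with frontier $Y$. Poincaré duality gives
$$H^2(N,Y;C)\cong H_{m-2}\big(E(N),E(N\cap\partial W)\big).\tag{5}$$
For $W=S^4$, the degree cocycle evaluates to the degree over $\Sigma_i$ of the dual class. We fix signs accordingly.

### 3.3. Markings

Let $f:F\to W$ be generic, and let $N_i$ be disjoint regular neighbourhoods of the $f(F_i)$, with frontiers $Y_i$. A *$P$-marking* of $f$ consists of:

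- a principal $G$-cover of $W-f(F)$ in which the meridians of $F_i$ have holonomy in $A_i$, so that the associated $Q_i$-cover extends over $N_i$;
- lifts $\hat f_i:F_i\to E(N_i)$ of the $f_i$.

We require one compatibility. If $\hat f_i(a)=[\tilde p,s]$ at a regular point $a$, and $s$ lies in the component of $qe_i$, then the meridian at $\tilde p$ has holonomy $qx_iq^{-1}$. Write $r_i:F_i\to\Sigma_i$ for the projection of $\hat f_i$.

Let $\tau_i$ be dual to $\hat f_i$ under (5). Since $N_i$ has an $(m-2)$-dimensional spine, duality shows that $H^1(N_i,Y_i;A_i)=0$ and that classes in $H^2(N_i,Y_i;A_i)$ are detected on meridian discs. So the compatibility says exactly that $\mu\tau_i=o(N_i,Y_i)$.

By Lemma 5, the classifying map from the exterior to $BG$ extends by maps $N_i\to Z_i$ with classes $\tau_i$, uniquely up to homotopy. We obtain
$$\Theta_f:W\to Z .$$

A based generic link map $f:\Sigma\to S^4$ has a tautological $P(f)$-marking with $r_i=\mathrm{id}$. Define $\theta(f)=[\Theta_f]$. Its degree is $(1,\dots,1)$. Changing the basing changes $(P(f),\theta(f))$ by an isomorphism, and all tuples $(q_i)$ arise in this way.

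Conversely, given a marking, choose the basing paths to correspond to the vertices $e_i$. Holonomy then gives a map $G_f\to G$ that preserves the $x_i$, and Lemma 2 yields:

**(∗)** *If $f$ is $P$-marked and each $r_i$ is onto on $\pi_1$, then $P(f)\cong(G,x_i,\lambda_ir_{i*})$.*

## 4. Proof of Theorem A

### 4.1. Invariance

Consider a generic link concordance of closed surfaces. By Lemma 2, the $G$-cover of a marking of one end extends over the complement of the concordance. The lifts extend by homotopy lifting. So the concordance is marked, and it gives a homotopy $S^4\times I\to Z$.

Together with (∗), this shows that the isomorphism class of $(P(f),\theta(f))$ is a link-homotopy invariant. It is therefore defined for all link maps.

### 4.2. From maps to marked manifolds

**Lemma 6.** *Let $W$ be $S^4$ or $S^4\times I$, and let $\Theta:W\to Z$ restrict on $\partial W$ to the maps of marked link maps. After a homotopy rel $\partial W$, there are disjoint compact connected codimension zero submanifolds $N_i$, meeting $\partial W$ in the given regular neighbourhoods, such that:*

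1. *$\Theta$ maps $N_i$ to $Z_i$, and maps the closure $X$ of $W-\bigcup N_i$ to $BG$;*
2. *the frontier $Y_i$ of $N_i$ is connected, and both maps $\pi_1Y_i\to\pi_1N_i\to Q_i$ are onto.*

*Proof.* Insert a mapping cylinder between $BG$ and each $Z_i$, and cut $W$ at regular values of the cylinder coordinates. This gives (1). We may assume that $\Theta$ is constant on a ball in $X$.

In this ball insert, for each $i$, an unknotted $(m-2)$-sphere whose normal discs map by $e_i$, and add its neighbourhood to $N_i$. Each insertion factors through the disc $e_i$, so it does not change the homotopy class. Now loops in $X$ realize all of $G$.

Since $(Z_i,BG)$ is 1-connected, a neighbourhood of an arc in $N_i$ with ends on $Y_i$ can be homotoped into $BG$ and transferred to $X$. After finitely many transfers, each component of $N_i$ has connected and $\pi_1$-surjective frontier. Then $X$ is connected.

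Finally, transfer neighbourhoods of disjoint arcs from $X$ to $N_i$, so as to connect $N_i$ and to realize generators of $Q_i$. The frontier of the resulting $N_i$ is again connected and $\pi_1$-surjective. ∎

**Lemma 7.** *Let $N\subset W$ be a compact connected codimension zero submanifold with connected, $\pi_1$-surjective frontier $Y$, and let $\Theta:(N,Y)\to(Z_i,BG)$. Let $\hat f:F_i\to E(N)$ represent the dual of $\tau(\Theta)$, with generic projection $f$ missing $Y$. Then the $G$-cover of $Y$ extends over $N-f(F_i)$, compatibly with $\hat f$, and the resulting map $N\to Z_i$ is homotopic to $\Theta$ rel $Y$.*

*Proof.* Let $U\subset N$ be the exterior of $f(F_i)$. The cycle $\hat f$ defines $\tau'\in H^2(N,U;C)$ mapping to $\tau(\Theta)$. Hence $o(N,Y)=\mu\tau(\Theta)$ vanishes on $(U,Y)$, and the lift to $BG$ extends over $U$.

The class $o(N,U)-\mu\tau'$ dies in $H^2(N,Y;A_i)$, so it comes from $H^1(U,Y;A_i)$. Twisting the extension by a suitable such class, we get $o(N,U)=\mu\tau'$. This is the required compatibility.

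On $(N,Y)$ the resulting map has class $\tau(\Theta)$. Since $H^1(N,Y;A_i)=0$, Lemma 5 gives the homotopy. ∎

We shall use that oriented bordism and homology agree in degrees at most three.

### 4.3. Injectivity

Suppose that $f$ and $f'$ have isomorphic invariants. After rebasing, they have the same system $P$, and there is a homotopy $\Theta:W=S^4\times I\to Z$ from $\Theta_f$ to $\Theta_{f'}$. Apply Lemma 6.

The dual of $\tau(\Theta|N_i)$ is a relative 3-dimensional class with boundary $[\hat f_i']-[\hat f_i]$. Represent it by a map $F_i\to E(N_i)$ of an oriented 3-manifold whose boundary consists of exactly these two copies of $\Sigma_i$. The space $E(N_i)$ is connected, so connected sums make $F_i$ connected. Make the projection to $N_i$ generic.

Lemma 7 gives a marked generic map $F\to W$ with ends $f$ and $f'$, such that $r_i:F_i\to\Sigma_i$ is the identity on both ends. By (∗) and Lemma 3, after interior finger moves every loop in $\ker r_{i*}$ is null-homotopic in the complement of the other components.

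Attach finitely many 2-cells to $F_i$ to kill $\ker r_{i*}$, obtaining a complex $K_i$, and map these cells to that complement. Since $2+2<5$, general position makes the cells for different $i$ disjoint. Thus the $K_i$ have disjoint images in $W$.

We claim that the two inclusions $j_0,j_1:\Sigma_i\to K_i$ are homotopic. The map $r_i$ extends to a common retraction $K_i\to\Sigma_i$, which identifies $\pi_1K_i$ with $\pi=\pi_1\Sigma_i$. So $j_0$ and $j_1$ can be made to agree on the 1-skeleton. The remaining obstruction lies in
$$H^2(\Sigma_i;\pi_2K_i)\cong(\pi_2K_i)_\pi .$$
Its image in $H_2(K_i)$ is $[j_1]-[j_0]$, which is zero because it bounds $F_i$. The sequence
$$H_3(\pi)\to(\pi_2K_i)_\pi\to H_2(K_i)$$
is exact and $H_3(\pi)=0$. So the obstruction vanishes, proving the claim.

Compose these homotopies with the maps $K_i\to W$, and push their interiors off $\partial W$. The result is a link concordance from $f$ to $f'$. By [BT, Theorem 5], $f$ and $f'$ are link-homotopic.

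### 4.4. Surjectivity

Let $\theta\in\pi_4(Z_P)$ have degree $(1,\dots,1)$. As above, Lemmas 6 and 7 represent it by a marked generic map $F\to S^4$ of closed connected surfaces. Each $r_i$ has degree one, and so is onto on $\pi_1$. We replace $F_i$ by $\Sigma_i$, one index at a time.

By (∗) and Lemma 3, after finger moves the exterior $N$ of the components other than $F_i$ has $\pi_1N=Q_i$. By §4.1 these moves preserve $\theta$. The map $\Theta$ sends $(N,\partial N)$ to $(Z_i,BG)$. Remove a collar and drill out arcs, so that $\partial N$ becomes connected and $\pi_1$-surjective. This does not change $\pi_1N$.

The bundle $E(N)\to\Sigma_i$ has simply connected fibre $\widetilde N$. It therefore has a section, and the Serre spectral sequence gives an exact sequence
$$\pi_2\widetilde N\to H_2(E(N))\to H_2(\Sigma_i).$$
By altering the section on the 2-cell we can realize any class of degree one, in particular the dual of $\tau(\Theta|N)$.

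Apply Lemma 7 to such a section. This replaces $F_i$ by $\Sigma_i$, with $r_i=\mathrm{id}$, and changes neither $\theta$ nor the other components. After $n$ steps we have a link map of $\Sigma$, and by (∗) its invariant is $(P,\theta)$. ∎

## 5. Tubes: proof of Theorem B

We follow the idea of [AMW] of viewing tubes as spheres with thin ends.

Cap a tube $T$ with the discs $D_i\times\{0,1\}$. Join their centres by vertical segments to the boundary of $B^{k+1}\times[-1,2]$. This gives a link of spheres, each with a lower and an upper *whisker*. A link homotopy of whiskered spheres, with free ends fixed, gives a link homotopy of tubes. To see this, compose with the collapse of $S^{k-1}\times I$ onto
$$\text{disc}\cup\text{whisker}\cup\text{sphere}\cup\text{whisker}\cup\text{disc}.$$

The lower whiskers base the spheres, and Lemma 1 identifies the reduced group with $RF_n$. The two $i$-th whiskers define a longitude $\ell_i\in Q_i$. The longitudes are link-homotopy invariants, by Lemma 2.

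Let $\varphi_T$ conjugate each $x_i$ by $\ell_i$. It expresses the top meridians in terms of the bottom ones, so it is multiplicative under stacking. The correspondence $\prod Q_i\to\mathrm{Aut}_C(RF_n)$ is a bijection [ABMW, §4.4]. Every tuple $(\ell_i)$ is realized by taking trivial spheres with suitable upper whiskers, and thickening the whiskers to tubes. It remains to show that the $\ell_i$ determine $T$ up to link homotopy.

**(a)** *For fixed generic spheres, an $i$-th whisker can be changed by link homotopy to any other that differs from it by a loop trivial in $Q_i$.*

Make the finger moves of Lemma 3 on the other spheres, away from the old and new whiskers. Homotope the whisker in their complement, missing the other whiskers by general position. Then undo the finger moves.

**(b)** *If generic spheres $S$ and $S'$ are link-homotopic, then $S$ with any whiskers is link-homotopic to $S'$ with some whiskers.*

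Take the homotopy to be simplexwise linear at each time, with the vertices following a generic path. All but finitely many stages are generic, and at every stage each sphere has an embedded point.

At a given time, choose whiskers and a meridian loop for each sphere. These persist over a neighbouring time interval. At the generic times in that interval the loops generate the reduced group, by their linking numbers and nilpotence. So every class of whisker has a representative that can be carried through the whole interval. Cover $[0,1]$ by finitely many such intervals, and use (a) to switch whiskers at generic times in the overlaps. This proves (b).

By [BPT] and (b), we may assume that the spheres of $T$ bound disjoint standard balls. Treat them one at a time. Push the $i$-th lower whisker off the $i$-th ball, across its own sphere, and make it an embedded arc. Then pull the ball along this arc to a standard position near the boundary, by an ambient isotopy. This fixes the other spheres and the lower whiskers already treated.

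The spheres and lower whiskers are now standard. By (a), the upper whiskers are determined by the $\ell_i$. ∎

## 6. Two components: proof of Theorem C

Here the $\lambda_i$ are trivial, $G=RF_2$ is the integral Heisenberg group, and $Q_i=\langle t\rangle$. Put $\Lambda=\mathbb Z[t^{\pm1}]$ and $w=2-t-t^{-1}$. The complex $C=C_*(\Sigma_i)\otimes\Lambda$ has zero differential, and $J=\ker\mu=w\Lambda$.

If $\Sigma_i$ has genus $g$, the fibre of $Z_i\to BQ_i\simeq S^1$ is
$$K(J,2)\times K(\Lambda^{2g},3)\times K(\Lambda,4).$$
Its homology groups in degrees $2,3,4$ are $J$, $\Lambda^{2g}$ and $\Gamma(J)\oplus\Lambda$, where $\Gamma(J)\subset J\otimes_{\mathbb Z}J$ consists of the symmetric tensors. These are free $\Lambda$-modules. So the Wang sequence gives
$$H_2Z_i=\mathbb Z,\qquad H_3Z_i=\mathbb Z^{2g},\qquad H_4Z_i=\Gamma(J)_t\oplus\mathbb Z,$$
where the subscript denotes coinvariants. The degree detects the last summand.

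We have $H_2G=\mathbb Z^2$, $H_3G=\mathbb Z$ and $H_4G=0$. In the Mayer–Vietoris sequence, the map $H_2G\to H_2Z_1\oplus H_2Z_2$ is onto by Lemma 4, hence bijective. Thus $\pi_3Z=H_3Z$ is generated by spheres in the two fibres. Composition with the suspended Hopf map vanishes in a product of Eilenberg–Mac Lane spaces, so (4) gives $\pi_4Z=H_4Z$. We get an exact sequence
$$0\to\Gamma(J)_t\oplus\Gamma(J)_t\to\ker(\deg)\to H_3G=\mathbb Z.\tag{6}$$

The component $\tau_{012}$ is a $\Lambda$-valued cocycle on $(Z_i,BG)$. Its square under the pairing $a\otimes b\mapsto a\bar b$ defines a homomorphism $\sigma_i:H_4Z\to\Lambda$. By duality, $\sigma_i(\theta(f))$ is the equivariant intersection number of $f_i$ with itself in the complement of the other component. This is Kirk's invariant, as normalized in [ST]. It vanishes for embeddings.

The map $\sigma_i$ sends the evident basis of the $i$-th copy of $\Gamma(J)_t$ to $w^2$ and $w^2(t^k+t^{-k})$, $k>0$. So $(\sigma_1,\sigma_2)$ is injective on the left term of (6), and there $\sigma_1$ takes values in $w^2\mathbb Z[w]$.

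The Fenn–Rolfsen link map [FR], with trivial handles added, has $\sigma_1=\pm w$. Its difference from the trivial link therefore has nonzero image in $H_3G$. No nonzero integer multiple of $w$ lies in $w^2\mathbb Z[w]$, so $\sigma_1$ is nonzero on every element of $\ker(\deg)$ with nonzero image in $H_3G$. Hence $(\sigma_1,\sigma_2)$ is injective on $\ker(\deg)$, and Theorem A applies. ∎

## 7. Undecidability: proof of Theorem D

### 7.1. Encoding an equation

Given an integer polynomial $D(w_1,\dots,w_r)$, form $(1-w_0)^2+w_0^2D^2$. Replace each variable by several copies, to obtain a polynomial $p$ on $\mathbb Z^N$ of degree at most one in each variable. Let $\Delta\subset\mathbb Z^N$ be the subgroup on which the copies agree. It is defined by finitely many linear forms $\ell$. Then $p(0)=1$ and $p\ge0$ on $\Delta$. Moreover, $p$ has a zero in $\Delta$ if and only if $D$ has an integer zero.

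Put
$$V'=\mathbb Z[y_1^{\pm1},\dots,y_N^{\pm1}]/\big((y_j-1)^2\big)_j,\qquad V=V'[t]/(t^2),\qquad A=\mathbb Z[t]/(t^2).$$
Write $[v]=\prod y_j^{v_j}=\prod(1+v_j(y_j-1))$. A polynomial of degree at most one in each variable defines a linear functional on $V'$, whose value at $[v]$ is its value at $v$. Let $\varepsilon$ be the functional of the constant polynomial $1$.

Let $T$ be free abelian on $y,y_1,\dots,y_N$. Let $y$ act by $1+t$ on both $V$ and $A$. Let $y_j$ act by multiplication on $V$ and trivially on $A$. Define
$$G=\big((A\oplus V)\rtimes T\big)\times\langle z\rangle .$$
It is generated by $x=1\in A$, $h=1+t\in V$, $z$, $y$ and the $y_j$. It is reduced, because $(y-1)^2$ and the $(y_j-1)^2$ act as zero. We index link components by these generators.

Put $d=yxy^{-1}$, so that $x,d$ is a basis of $A$. Let $\psi,\zeta,\phi:G\to\mathbb Z$ be the exponent sums of $h,z,y$. On $V$ we have $\psi(a+tb)=\varepsilon(a)$. Finally, put
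$$H=\{a+t\,p(a)\ :\ a\in V',\ \ell(a)=0\text{ for all }\ell\}\subset V.$$
This subgroup contains $h$, and a finite generating set can be computed.

**Lemma 8.** *(i) If $p$ has a zero in $\Delta$, there is $q\in T$ with $qxq^{-1}=d$ and $q^{-1}hq\in H$.*

*(ii) Otherwise, if $k\in H$ and $g\in G$ satisfy $gkg^{-1}\in H$, then $\psi(k)\phi(g)=0$.*

*Proof.* (i) For a zero $v$, take $q=y[-v]$. Then $q^{-1}hq=[v]\in H$.

(ii) The element $g$ acts on $V$ as $(1+bt)[v]$ for some $v$, where $b=\phi(g)$. Write $k=a+t\alpha$ with $\alpha=p(a)$, and suppose that $b\,\varepsilon(a)\ne0$. From
$$0=\ell([v]a)=\ell(a)+\ell(v)\varepsilon(a)$$
we get $v\in\Delta$.

Put $\beta=p([v]a)$. Comparing coefficients of $t$ gives $ba=\beta[-v]-\alpha$. In particular $(\alpha,\beta)\ne(0,0)$. Applying the functionals $p$ and $p([v]\,\cdot\,)$ gives
$$(b+1)\alpha-p(-v)\beta=0,\qquad p(v)\alpha+(b-1)\beta=0 .$$
The determinant is $b^2-1+p(v)p(-v)\ge1$, a contradiction. ∎

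### 7.2. The links

Start with a trivial link of spheres, one for each generator. To each sphere attach 1-handles along loops representing the following elements.

| Component | Loops |
|---|---|
| $x$ | $h$ and generators of $H$ |
| $h$ | $z$ |
| $z$ | $x$ |
| $y$ | $z$ |
| $y_j$ | $x,z,y,y_1,\dots,y_N$ |

Each handle makes its loop commute with the meridian of its component.

For $s=0,1,2$, let $K_s\subset B^3$ be the closure of the $s$-th power of the Borromean string link. Place $S^1\times K_s$ in a tubular neighbourhood $S^1\times B^3$ of a loop representing $d$. Tube the three tori to the components $x,h,z$, so that their base meridians become $x,h,z$. Call the result $L_s$. The link $L_0$ is ribbon.

We compute the reduced group of $L_s$. In it $x,h,z$ commute. The image of $\pi_1(B^3-K_s)$ is nilpotent and normally generated by these elements, so it is abelian. By van Kampen, the tori add only the relations that $d$ commutes with $x,h,z$.

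It follows that $z$ is central, that $y$ and the $y_j$ commute, and that $\langle x,d\rangle$ is normal and centralized by $h$ and the $y_j$. The normal closure of $h$ is a cyclic $T$-module killed by $(y-1)^2$ and the $(y_j-1)^2$. So the reduced group is a quotient of $G$. Since $G$ satisfies all the relations, it equals $G$.

The longitudes of $K_s$ are trivial in $G$. Hence the three links have the same system $P$, with
$$H_x=H,\qquad H_h=\langle z,d\rangle\cong\mathbb Z^2,\qquad H_z=\langle x,d\rangle\cong\mathbb Z^2,\qquad H_y=\langle z\rangle.\tag{7}$$

Let $c\in H_4(G)$ be the fundamental class of $\langle x,d,h,z\rangle\cong\mathbb Z^4$, and put $\theta_s=\theta(L_s)$.

**Lemma 9.** *The Hurewicz image of $\theta_1-\theta_0$ is the image of $\pm c$. Moreover $\theta_2-\theta_0=2(\theta_1-\theta_0)$.*

*Proof.* Let $X_s$ be the exterior of the $s$-th string link. Identify the tubular neighbourhoods of the strings by their zero framings. The maps to $Z$ then agree outside $S^1\times X_s$. On that piece they are given by abelianization, with values in $B\mathbb Z^4\to BG$.

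The manifold $X_1\cup-X_0$ is zero-surgery on the Borromean rings, which is the 3-torus. Its abelianization map has degree $\pm1$. This gives the first assertion.

The link $L_2$ arises from $L_0$ by modifications in two disjoint regions, and either modification alone gives $L_1$. By Lemma 4, $\pi_4Z$ is the reduced framed bordism group of $Z$. There, the effect of changing a map inside a region $R$ is represented by $R\cup-R$, carrying the new and old maps. It does not depend on the map outside $R$. This gives the second assertion. ∎

### 7.3. The solvable case

We show that $c$ dies in $H_4(Z_x)$.

Let $q$ be as in Lemma 8(i). Then $h$ preserves the components of $\widetilde\Sigma_x$ containing $e_x$ and $qe_x$. So $(h-1)e_x$ and $(h-1)qe_x$ are boundaries in $C$.

Put $R=\mathbb Z[h^{\pm1},z^{\pm1}]$. Let $Z'$ be defined by (1) and (2) from the complex
$$R^2\xrightarrow{\,h-1\,}R^2\longrightarrow\langle x,d,h,z\rangle,$$
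where the two basis elements go to $x$ and $d$. Send these basis elements to $e_x$ and $qe_x$, and choose bounding 1-chains. This gives a map $Z'\to Z_x$ extending $B\mathbb Z^4\to BG$.

Since $h-1$ is injective, passing to its cokernel is a homotopy equivalence on the fibres (3). Thus $Z'\simeq B\langle h\rangle\times Z''$, where $Z''$ is defined from $\mathbb Z[z^{\pm1}]^2\to\langle x,d,z\rangle$.

The space $Z''$ fibres over $B\langle z\rangle$ with fibre $K(J,2)$, where $J=(z-1)\mathbb Z[z^{\pm1}]^2$. Now $H_3(K(J,2))=0$, and $z-1$ is injective on $J$. The Wang sequence gives $H_3(Z'')=0$. So the 3-torus on $x,d,z$ dies in $Z''$, and $c$ dies in $Z'$.

By Lemma 9 and (4), $\theta_1-\theta_0$ has order at most two, and hence $\theta_2=\theta_0$. By Theorem A, $L_2$ is link-homotopic to $L_0$.

### 7.4. The unsolvable case

Define $\bar Z=\bigcup\bar Z_i$ in the same way as $Z$, with $C$ replaced by $H_0(C)=\mathbb Z[Q_i/H_i]$. Let $\bar\theta\in H_4(\bar Z;\mathbb R)$ be the image of $\theta$. Its vanishing is a link-homotopy invariant.

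*For a ribbon link, $\bar\theta=0$.* Such a link bounds disjoint handlebodies $F_i\subset B^5$, and $\pi_1\Sigma_i\to\pi_1F_i$ is onto. By Lemma 2 the handlebodies have the same $G$ and the same $H_i$. Their fundamental classes, with coefficients in $\mathbb Z[Q_i/H_i]$, extend the map $S^4\to\bar Z$ over $B^5$, exactly as in §3.3.

By Lemma 9 it therefore suffices to show that $c\ne0$ in $H_4(\bar Z;\mathbb R)$. We find $\kappa\in H^4(G;\mathbb R)$, with $\kappa(c)\ne0$, that extends over each $\bar Z_i$. By Mayer–Vietoris it then extends over $\bar Z$.

The group $G$ is a lattice in the contractible Lie group $G_{\mathbb R}$ obtained by tensoring $A,V,T,\langle z\rangle$ with $\mathbb R$. Let $a_0+a_1t$ be the $A$-coordinate, and let $\hat\psi,\hat\zeta:G_{\mathbb R}\to\mathbb R$ be the homomorphisms extending $\psi,\zeta$. From now on $\mathrm d$ denotes the exterior derivative. The forms
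$$\eta=\mathrm da_0\wedge\mathrm da_1,\qquad\kappa=\mathrm d\hat\psi\wedge\mathrm d\hat\zeta\wedge\eta$$
are invariant, and $\kappa(c)=\pm1$.

**An extension principle.** Let $u:G\to B$ be a crossed homomorphism to a $Q_i$-module. Suppose that $u\mu:\mathbb Z[Q_i/H_i]\to B$ is onto, with kernel $J$. Then the Bockstein $\delta u\in H^2(G;J)$ extends over $\bar Z_i$.

Indeed, lift $u$ to a normalized cochain $\tilde u$ with values in $\mathbb Z[Q_i/H_i]$. By (1) and (2), $\delta\tilde u-\tau$ is a $J$-valued cocycle on $\bar Z_i$, and it restricts to $\delta u$. Classes pulled back from $Q_i$ also extend. So do cup products of these classes under $Q_i$-invariant pairings.

**The components $y_j$.** Here $\kappa$ is pulled back from $Q_i$.

**The components $h,z,y$.** In each case $\kappa=\pm\langle\kappa',u\rangle$, where $u$ is as in the principle and $\kappa'\in H^3(Q_i;\mathrm{Hom}(B,\mathbb R))$.

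- For $h$, take $u=\psi$ and $\kappa'=\zeta\eta$.
- For $z$, take $u=\zeta$ and $\kappa'=\psi\eta$.
- For $y$, write the Heisenberg quotient $A\rtimes\langle y\rangle$ as $B\rtimes\langle x\rangle$, where $B=\langle y,tA\rangle$, and let $u$ be the $B$-coordinate. The class $\eta$ vanishes on $B$, since $a_0=0$ there. By the Wang sequence, $\eta=\langle\eta',u\rangle$ for some $\eta'\in H^1(\langle x\rangle;\mathrm{Hom}(B,\mathbb R))$. Take $\kappa'=\psi\zeta\eta'$.

By Shapiro's lemma and (7),
$$H^3\big(Q_i;\mathrm{Hom}(\mathbb Z[Q_i/H_i],\mathbb R)\big)=H^3(H_i;\mathbb R)=0.$$
So $\kappa'=\delta\kappa''$ for some $\kappa''\in H^2(Q_i;\mathrm{Hom}(J,\mathbb R))$. Then $\kappa=\pm\langle\kappa'',\delta u\rangle$, which extends.

**The component $x$.** This is where unsolvability is used. Put $S=Q_x/H$. The homomorphisms $\phi$ and $\zeta$ vanish on $H$, so they define functions on $S$. Let $u:G\to A$ be the $A$-coordinate. Then $u\mu(s)=1+\phi(s)t$. Thus $J\subset\mathbb Z[S]$ is the common kernel of the functions $1$ and $\phi$, extended linearly.

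By Lemma 8(ii), $\psi$ vanishes on the stabilizer of every pair $(s,s')$ with $\phi(s)\ne\phi(s')$. On such pairs we can therefore choose a function $\nu$ with
$$\nu(qs,qs')=\nu(s,s')+\psi(q)\qquad(q\in Q_x).$$
Define bilinear forms on $\mathbb R[S]$ by
$$\gamma(s,s')=(\zeta(s')-\zeta(s))(\phi(s')-\phi(s)),\qquad\beta(s,s')=\nu(s,s')\,\gamma(s,s'),$$
where $\beta(s,s')=0$ if $\phi(s)=\phi(s')$. The form $\gamma$ is invariant, and $q^*\beta=\beta+\psi(q)\gamma$. Also
$$\gamma=1\otimes\zeta\phi-\phi\otimes\zeta-\zeta\otimes\phi+\zeta\phi\otimes1,$$
which vanishes on $J\times J$. Hence $\beta$ is invariant on $J\times J$, and $\beta(\delta u,\delta u)$ extends over $\bar Z_x$. We show that this class equals $-2\kappa$.

Using a partition of unity, lift $\mathrm da_0+t\,\mathrm da_1$ to a $G$-equivariant 1-form $\omega$ on $G_{\mathbb R}$ with values in $\mathbb R[S]$, locally in a finite-dimensional subspace. For a function $f$ on $S$, write $\omega_f=\langle f,\omega\rangle$. Then $\omega_1=\mathrm da_0$ and $\omega_\phi=\mathrm da_1$. The form $\mathrm d\omega$ has values in $J\otimes\mathbb R$ and represents $\delta u$. Moreover
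$$\gamma(\omega,\mathrm d\omega)=\omega_1\wedge\mathrm d\omega_{\zeta\phi}-\omega_\phi\wedge\mathrm d\omega_\zeta .$$

Consider the forms
$$\xi_3=(\beta-\hat\psi\gamma)(\omega,\mathrm d\omega),\qquad\xi_2=\omega_1\wedge\omega_{\zeta\phi}-\omega_\phi\wedge\omega_\zeta-2\hat\zeta\,\eta .$$
The first is $G$-invariant by the transformation rule for $\beta$. The second is $G$-invariant because it is obtained by applying the invariant kernel $(\zeta(s')-\hat\zeta)(\phi(s')-\phi(s))$ to $(\omega,\omega)$. Differentiating gives
$$\mathrm d\xi_3=\beta(\mathrm d\omega,\mathrm d\omega)-\mathrm d\hat\psi\wedge\gamma(\omega,\mathrm d\omega),\qquad\mathrm d\xi_2=-\gamma(\omega,\mathrm d\omega)-2\,\mathrm d\hat\zeta\wedge\eta .$$
Therefore
$$\beta(\mathrm d\omega,\mathrm d\omega)+2\kappa=\mathrm d\big(\xi_3+\mathrm d\hat\psi\wedge\xi_2\big),$$
and $\kappa$ extends over $\bar Z_x$.

It follows that $\bar\theta(L_2)=\pm2c\ne0$. So $L_2$ is not link-homotopic to any ribbon link, with any parametrization. ∎
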